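\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Asymptotic stability without spectral assumptions]{Asymptotic stability without spectral assumptions for one dimensional ground states of nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the nonlinear Schr\"odinger equation on the line when the nonlinearity behaves at the origin like an irrational power $p>5$, and is an arbitrary smooth function elsewhere. We prove that even solutions which stay close to a ground state with nonzero mass slope converge locally to the family of ground states. Nothing is assumed on internal modes, threshold resonances or the Fermi golden rule.
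\end{abstract}

\section{Introduction}

\subsection{The nonlinear Schr\"odinger equation near a solitary wave}

This paper is concerned with solutions, even in $x\in\R$, of
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu+\partial_x^2u+F(|u|^2)u=0,
\end{equation}
where $F$ is real valued and $F(0)=0$. A ground state of frequency $\mu>0$ is an even, positive, exponentially decaying solution of
\[ Q''-\mu Q+F(Q^2)Q=0 \]
such that $Q'<0$ on $(0,+\infty)$. It generates the standing wave $e^{i\mu t}Q$. We fix a ground state $Q_{\mu_0}$. By phase plane analysis, it belongs to a smooth family $Q_\mu$, with $Q_\mu(x)\sim c_\mu e^{-\sqrt\mu|x|}$ at infinity and $|\partial_\mu Q_\mu|\lesssim\jb xQ_\mu$, uniformly for $\mu$ near $\mu_0$. The mass is $\mathcal M(\mu)=\int Q_\mu^2$. If $\mathcal M'(\mu_0)>0$, the standing wave is orbitally stable \cite{GSS}. The question is whether nearby solutions then settle down to standing waves.

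Setting $u=e^{i\mu t}(Q+\eta)$ and discarding higher order terms gives
\begin{equation}\label{lin}
i\partial_t\eta+\partial_x^2\eta-\mu\eta+\mathcal V\eta=0,\qquad \mathcal V\eta=V_1\eta+V_2\bar\eta,
\end{equation}
with $V_2=F'(Q^2)Q^2$ and $V_1=F(Q^2)+V_2$. The operators $L_\pm=-\partial_x^2+\mu-V_1\mp V_2$ satisfy $L_-Q=0$, $L_+Q'=0$ and $L_+\partial_\mu Q=-Q$.

\subsection{The spectral assumptions}

Solutions of \eqref{lin} that oscillate without decaying can come from embedded eigenvalues, from internal modes (frequencies in $(0,\mu)$), or from a resonance at the threshold $\mu$. Collot, Germain and Pacherie \cite{CGP} proved that the first never occur in dimension one; see Kim \cite{Kim} for pure powers in all dimensions. The other two do occur.

For general nonlinearities, asymptotic stability has been proved assuming that there is no resonance, and that internal modes either are absent \cite{CG} or are damped according to a Fermi golden rule \cite{BP,BS,Cu}. This rule, which goes back to Sigal \cite{Sigal}, is the nonvanishing of certain integrals of generalized eigenfunctions. It has been verified for perturbations of the cubic equation by Martel \cite{Martel} and by Cuccagna and Maeda \cite{CM1}; see also \cite{Rialland}. Rules of higher order are assumed in \cite{CM2}, where the lack of smoothness of $|u|^{p-1}u$ limits the order that can be reached. The resonance of the cubic equation is treated in \cite{LL}, using its algebraic structure.

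Some hypothesis on $F$ is unavoidable. The cubic equation has even breathers arbitrarily close in $H^1$ to its soliton \cite{SY}. We show that a hypothesis on the behavior of $F$ at the origin can replace all the spectral ones.

\subsection{Main result}

We assume that $F\in C^\infty((0,+\infty))$ and that, for some $a\neq0$, some \emph{irrational} $p>5$ and some $p'>p$,
\begin{equation}\label{F}
F(s)=as^{\frac{p-1}2}+O\big(s^{\frac{p'-1}2}\big),\qquad F^{(j)}(s)=O\big(s^{\frac{p-1}2-j}\big)\quad(j\geq1)
\end{equation}
as $s\to0$.

\begin{thm}\label{main}
Assume \eqref{F} and $\mathcal M'(\mu_0)\neq0$. There exists $\delta>0$ with the following property. If $u\in C([0,+\infty),H^1)$ is an even solution of \eqref{NLS} such that
\begin{equation}\label{close}
\inf_{\theta\in\R}\|u(t)-e^{i\theta}Q_{\mu_0}\|_{H^1}\leq\delta
\end{equation}
for all $t\geq0$, then there are $C^1$ functions $\theta(t)$ and $\mu(t)$ such that, for every $R>0$,
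\[ \sup_{|x|\leq R}\big|u(t,x)-e^{i\theta(t)}Q_{\mu(t)}(x)\big|+|\theta'(t)-\mu(t)|+|\mu'(t)|\longrightarrow0\qquad\text{as }t\to+\infty. \]
\end{thm}

There may be any number of internal modes, with any arithmetic relations between their frequencies and $\mu$. There may be a threshold resonance, and any of the Fermi golden rule coefficients may vanish. No frequency other than the zeros of $\mathcal M'$ is excluded. On the other hand, the theorem is limited to even solutions and to local convergence. We obtain no rate, and we do not prove that $\mu(t)$ has a limit.

The mechanism is as follows. The positivity argument of \cite{CGP} implies that a perturbation which does not radiate decays more slowly than $Q$. It therefore overtakes the soliton at some large distance. The solution rotates at different speeds on the two sides of that point, so it must vanish in between. At a zero the nonlinearity is singular, and we prove that this singularity emits waves of high frequency which nothing can cancel.

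The reduction to a rigidity statement follows the scheme of Martel and Merle \cite{MM}, with a notion of non-radiating solution related to \cite{Tao}. The nonlinear term in the virial identity is absorbed in the spirit of \cite{KMM}. That zeros of a solution limit its regularity was shown in \cite{CDW}.

\subsection{Implications for the asymptotic stability of solitary waves}

Orbital stability provides \eqref{close}, so that we obtain the following.

\begin{cor}
Assume \eqref{F} and $\mathcal M'(\mu_0)>0$. Then the conclusion of Theorem \ref{main} holds for all even initial data close enough to $Q_{\mu_0}$ in $H^1$.
\end{cor}

For irrational $p>5$, this applies to $|u|^{p-1}u-|u|^{q-1}u$ with $q>p$, and to $|u|^{p-1}u/(1+|u|^{p-1})$, at every frequency where the mass slope is positive. Theorem \ref{main} also excludes breathers: an even solution which satisfies \eqref{close} and is periodic in time up to a phase is a standing wave.

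\section{Proof of Theorem \ref{main}}

We write $f(z)=F(|z|^2)z$ and $f_0(z)=|z|^{p-1}z$. By \eqref{F}, $|\nabla^lf(z)|\lesssim|z|^{p-l}$ for $0<|z|\lesssim1$. We fix an even bump function $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The letter $N$ denotes an arbitrarily large integer.

\subsection{Limits as $t\to+\infty$}

A solution $U\in C(\R,H^1)$ is called \emph{non-radiating} if it is even and
\begin{equation}\label{NR}
\int_t^{t+L^2}\!\!\int_L^{2L}|\partial_xU|^2\,dx\,dt'\leq C_0\qquad\text{for all }t\in\R,\ L\geq1.
\end{equation}

\begin{lem}\label{limit}
Let $u$ be as in Theorem \ref{main}, with $\delta$ small, and let $t_n\to+\infty$. A subsequence of $u(t_n+\cdot)$ converges locally uniformly to a non-radiating solution which satisfies \eqref{close} for all $t\in\R$. The constant $C_0$ does not depend on $\delta$.
\end{lem}

\begin{proof}
Convergence to a solution satisfying \eqref{close} follows from the Arzel\`a--Ascoli theorem and local well-posedness in $H^1$. Take $\beta\in C_c^\infty((\frac12,3))$ real, equal to $1$ on $[1,2]$, and set $\zeta(x)=\int_0^x\beta^2$. For a Lipschitz function $L(t)$, the quantity $I_L=\int\zeta(x/L)\Im(\bar uu_x)\,dx$ satisfies
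\[ I_L'=\frac1L\int\beta^2\Big(\frac xL\Big)\Big[2|u_x|^2-\Pi-\frac{xL'}L\Im(\bar uu_x)\Big]dx-\frac1{2L^3}\int\zeta'''\Big(\frac xL\Big)|u|^2dx, \]
where $\Pi=\int_0^{|u|^2}sF'(s)\,ds=O(|u|^6)$. With $\beta=\beta(x/L)$, we have
\[ \int\beta^2|u|^6\leq\|u\|^2_{L^2(x>L/2)}\|\beta u^2\|_\infty^2\lesssim\|u\|^2_{L^2(x>L/2)}\big(\|\beta u_x\|_2^2+L^{-2}\big). \]
The first factor is small if $L\geq L_0$, with $L_0$ large and $\delta$ small. Hence
\begin{equation}\label{vir}
I_L'\geq\frac1L\int_L^{2L}|u_x|^2dx-C\Big(\frac1{L^3}+\frac{L'^2}L\Big).
\end{equation}
Given $\ell\geq L_0$ and $t_1<t_2$, choose $L^2=\ell^2+\min(t-t_1,t_2-t)$. This gives $I_\ell(t_2)\geq I_\ell(t_1)-C/\ell$. Since $I_\ell$ is bounded, its upper and lower limits differ by at most $C/\ell$. Integrating \eqref{vir} with $L\equiv\ell$ on intervals of length $\ell^2$ now gives \eqref{NR} for $L\geq L_0$. For $L\leq L_0$ it follows from the $H^1$ bound.
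\end{proof}

The rest of the paper is devoted to the following rigidity statement.

\begin{prop}\label{rigid}
Given $C_0$, there is $\delta>0$ such that every non-radiating solution satisfying \eqref{close} on $\R$ is of the form $e^{i\theta+i\mu t}Q_\mu$.
\end{prop}

\subsection{Behavior near $x=+\infty$ of non-radiating solutions}

Let $U$ be as in Proposition \ref{rigid}. The constants below are uniform for small $\delta$.

\begin{lem}\label{decay}
There is $\gamma>0$ such that $|U(t,x)|^{p-1}\lesssim\jb x^{-2-2\gamma}$.
\end{lem}

\begin{proof}
Let $L$ be large and $v=\zeta U$, where $\zeta$ is a bump function adapted to $|t-t_0|\leq L^2$, $L\leq x\leq4L$. On this time interval, $q(t)=L^{-1}+\|U_x(t)\|_{L^2(L,4L)}$ is bounded, and bounded in $L^2_t$ by \eqref{NR}. Also $\|U(t)\|_{L^\infty(L,4L)}^2\lesssim q(t)$. The Duhamel formula and the dispersive estimate give
\[ \|v(t)\|_\infty\lesssim\int_{t_0-L^2}^t\frac{L^{-1/2}q(s)+\|U(s)\|^2_{L^2(x>L)}\,q(s)^{\frac{p-3}2}\|v(s)\|_\infty}{|t-s|^{1/2}}\,ds. \]
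Since $\frac{p-3}2>1$, H\"older's inequality shows that $\int|t-s|^{-1/2}q^{\frac{p-3}2}ds\lesssim1$. The second term can thus be absorbed, and $\|v\|_\infty\lesssim L^{-1/2}(\log L)^{1/2}$. We conclude since $p-1>4$.
\end{proof}

A \emph{packet} of frequency $\lambda$, focusing at $(t',x')$, is a free solution
\begin{equation}\label{packet}
\Phi(t,x)=\int\alpha(\kappa)e^{i\lambda\kappa(x-x')-i\lambda^2\kappa^2(t-t')}d\kappa,\qquad\alpha\in C_c^\infty(\R\setminus\{0\}).
\end{equation}
It is $O(\jb{\lambda^2(t-t')}^{-1/2})$ everywhere. It is $O((1+\lambda^2|t-t'|+\lambda|x-x'|)^{-N})$ unless $\frac{x-x'}{2\lambda(t-t')}$ is close to the support of $\alpha$.

We use Fourier multipliers in time. Let $D=-i\partial_t$, with symbol $\tau$, and let $\|\cdot\|$ be the norm of $L^\infty_t(\R)$. For $k\in2^{\mathbb Z}$, let $P_k^\pm$ be the Littlewood--Paley projections on $\pm\tau\approx k^2$. Set $P_k=P_k^++P_k^-$ and $P_{\leq k}=1-\sum_{k'>k}P_{k'}$. Finally, let $\omega=\sqrt\tau$ for $\tau>0$ and $\omega=-i\sqrt{-\tau}$ for $\tau<0$. For $y\geq0$, the operator norms on $L^\infty_t$ satisfy
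\begin{equation}\label{kernel}
\|P_k^+e^{-y\omega}\|\lesssim e^{-cky},\qquad\|P_k^-e^{\pm y\omega}\|\lesssim\jb{ky}^{1/2},
\end{equation}
and division by $\omega$ gains a factor $k^{-1}$. The kernel of $P_k^-e^{-y\omega}$ is a multiple of a packet, concentrated at the \emph{positive} time lag $t\approx y/k$.

In the next two lemmas, $\xi=U-S$, where $S$ is even, $S$ and $S_x$ decay exponentially uniformly in $t$, and
\[ g:=-(i\partial_t+\partial_x^2)\xi\quad\text{satisfies}\quad\|g(x)\|\lesssim\jb x^{-2}. \]
By Lemma \ref{decay} one may take $S=0$, in which case $g=f(U)$.

\begin{lem}\label{rep}
For every packet, $\iint_{\R^2}g\bar\Phi=0$. Moreover,
\begin{align}
P_k\xi(x)&=\int_\R P_k\frac{e^{-|x-x'|\omega}}{2\omega}g(x')\,dx',\label{green}\\
P_k^-\xi(x)&=-\int_x^{+\infty}P_k^-\frac{\sinh((x'-x)\omega)}\omega g(x')\,dx'.\label{volt}
\end{align}
\end{lem}

\begin{proof}
A packet is the $x$ derivative of another packet, and for large $t$ it is concentrated in $|x|\approx|t|$. By \eqref{NR}, $\|\xi_x(t)\|_{L^2(|x|\approx|t|)}$ tends to zero along sequences $t\to\pm\infty$. So does $\int_{x>x_0}\xi\bar\Phi\,dx$, and so does the integral over $\R$. Integrating their time derivatives gives the first claim and, in the sense of distributions in $x_0$,
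\[ \int(\xi_x\bar\Phi-\xi\bar\Phi_x)(t,x_0)\,dt=\iint_{x>x_0}g\bar\Phi. \]
The double integrals converge absolutely because $\|\Phi(x)\|_{L^1_t}\lesssim\jb x^{1/2}$. Taking for $\bar\Phi$ the kernels of $P_k^-e^{\mp(x-x_0)\omega}$, we obtain
\[ P_k^-(\partial_x\pm\omega)\xi(x)=\int_x^{+\infty}P_k^-e^{\mp(x'-x)\omega}g(x')\,dx'. \]
The identity with the upper sign also holds for $P_k^+$, since $\xi$ is a bounded solution of $\xi''-D\xi=-g$. Subtracting the two signs gives \eqref{volt}. Adding the upper identity to its mirror image gives \eqref{green}.
\end{proof}

\begin{lem}(Maximum principle and smoothing)\label{maxp}
Let $x_0\geq-1$, $y=x-x_0$ and $M=\sup_{y\geq0}\|\xi(x)\|$. Assume that $\|g(x)\|\leq B\jb y^{-2-\gamma}$ for $y\geq0$. Then
\[ M\lesssim\|\xi(x_0)\|+B,\qquad\|P_k\xi(x)\|\lesssim(\|\xi(x_0)\|+B)(ky)^{-1/2}\quad\text{for }ky\geq1. \]
If $\xi=U$, then also $\|\partial_tU(x)\|\lesssim My^{-2}$.
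\end{lem}

\begin{proof}
With $y'=x'-x_0$, solving the Dirichlet problem gives
\begin{equation}\label{dir}
P_k^+\xi(x)=P_k^+e^{-y\omega}\xi(x_0)+\int_0^{+\infty}P_k^+\frac{e^{-|y-y'|\omega}-e^{-(y+y')\omega}}{2\omega}g(x')\,dy'.
\end{equation}
The operator in the integral has norm $\lesssim\min(y',k^{-1})e^{-ck|y-y'|}$. Together with \eqref{volt}, this yields, for any fixed $\vartheta>0$ and $ky\geq\vartheta$,
\begin{equation}\label{Pk}
\|P_k\xi(x)\|\lesssim_\vartheta e^{-cky}(\|\xi(x_0)\|+B)+\frac1k\int_{y/2}^{+\infty}(ky')^{1/2}\|P_kg(x')\|\,dy'.
\end{equation}
This proves the bound on $P_k\xi$, for $ky\geq\vartheta$.

Now let $v=P_{\leq k}\xi$ with $k\approx\vartheta/y$. Then $\|v''(x')\|\lesssim k^2M+B\jb{y'}^{-2-\gamma}$. Taylor's formula on an interval of length $1/k$ gives $\|v'(x')\|\lesssim kM+B\jb{y'}^{-1-\gamma}$. Hence $\|v(x)\|\lesssim\|\xi(x_0)\|+\vartheta M+B$. We add the higher frequencies and choose $\vartheta$ small to get the bound on $M$.

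For $\xi=U$ we may take $B\lesssim M$. Suppose that $\|P_kU(x)\|\lesssim M(ky)^{-s}$ for $ky\geq1$, where $0<s<2$. Then the $C^{s/2}_t$ seminorm of $U(x)$ is $\lesssim My^{-s}$, so that $\|P_kf(U)(x)\|\lesssim My^{-2}(ky)^{-s}$. By \eqref{Pk}, $s$ improves to $s+\frac12$. Starting from $s=\frac12$ we reach $s=\frac94$, which gives the last claim.
\end{proof}

\subsection{The distance at which the soliton is overtaken}

Suppose that Proposition \ref{rigid} fails. We then have a sequence of non-radiating solutions $U=U_n$, with $\delta_n\to0$, none of which is a standing wave. From now on we omit the index $n$ and pass to subsequences freely. Implicit constants do not depend on $n$.

Fix a real $\varphi\in C_c^\infty((-1,1))$ with $\int Q_{\mu_0}\varphi>0$ and $\int\partial_\mu Q_{\mu_0}\varphi\neq0$. Define $\theta(t)$ and $\mu(t)$ by
\begin{equation}\label{mod}
\int U(t)\varphi=e^{i\theta(t)}\int Q_{\mu(t)}\varphi,
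\end{equation}
and set $S=e^{i\theta(t)}Q_{\mu(t)}$ and $\xi=U-S$. Differentiating \eqref{mod} gives
\begin{equation}\label{mod2}
|\theta'(t)-\mu(t)|+|\mu'(t)|\lesssim\sup_{|x|\leq1}|\xi(t,x)|.
\end{equation}
For a large fixed $x_0$, let $\eps=\sup_{|x|\leq x_0}\|\xi(x)\|$, which tends to $0$.

\begin{lem}\label{size}
We have $\eps>0$. Choose $t_0$ with $\sup_{|x|\leq x_0}|\xi(t_0,x)|\geq\eps/2$, and set $\mu=\mu(t_0)$, $Q=Q_\mu$. Then $|\theta'(t)-\mu|+|U-e^{i\theta(t)}Q|\lesssim\eps$ on $\R^2$.
\end{lem}

\begin{proof}
By \eqref{mod2}, $g=f(U)-f(S)+O(\eps e^{-c|x|})$. By Lemma \ref{decay}, Lemma \ref{maxp} applies with $B\lesssim\eps+x_0^{-\gamma}M$. For $x_0$ large this gives $|\xi|\lesssim\eps$ on $\R^2$. In particular $\eps=0$ would make $U$ a standing wave.

Next, $|U_t|\lesssim\jb x^{-2}$ by Lemma \ref{maxp}, so $|\xi_{xx}|\lesssim\jb x^{-2}$. By interpolation, $|\xi_x|\lesssim\eps^{1/2}\jb x^{-1}$. The conserved energy $E(U)=\int(|U_x|^2-\int_0^{|U|^2}F)\,dx$ therefore equals $E(Q_{\mu(t)})+O(\eps)$ at every time. Since $\frac d{d\mu}E(Q_\mu)=-\mu\mathcal M'(\mu)\neq0$, we get $|\mu(t)-\mu|\lesssim\eps$ for all $t$.
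\end{proof}

Given any \emph{base time}, we translate it to $t=0$, rotate $U$ so that $\theta(0)=0$, and write $U=e^{i\mu t}(Q+\eta)$. Then
\begin{equation}\label{eta}
|\eta|\lesssim\eps\jb t,\qquad\eta''-(\mu+D)\eta=-h,\qquad h:=f(Q+\eta)-f(Q).
\end{equation}
When $D$ acts on $\eta$ or $h$, we call its symbol $\sigma$, so that $\tau=\mu+\sigma$. Lemma \ref{rep} applies to $e^{i\mu t}\eta$.

Let $\psi\in C_c^\infty((-\infty,0))$. The multipliers $\psi(\sigma)\cosh(y\omega)$ and $\psi(\sigma)\omega^{-1}\sinh(y\omega)$ are smooth in $\sigma$. They act on $L^\infty_t$ and on $\jb tL^\infty_t$ with norm
\begin{equation}\label{slow}
O(e^{\kappa|y|})\qquad\text{for some }\kappa=\kappa(\psi)<\sqrt{\mu_0}.
\end{equation}

\begin{lem}\label{liou}
In this lemma $\mu=\mu_0$. Let $\eta$ be a continuous even solution of \eqref{lin} with $|\eta|\lesssim\jb t$. Assume that $|\psi(D)\eta|\lesssim_\psi\jb tQ^{p-1}$ for every $\psi\in C_c^\infty((-\infty,0))$. Then $\eta(0)=c\,\partial_\mu Q+ic'Q$ with $c,c'\in\R$.
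\end{lem}

\begin{proof}
The pair $Z=(\psi(D)\eta,\psi(D)\bar\eta)$ solves, with $\sigma=D$,
\[ Z''=\begin{pmatrix}\mu+\sigma&0\\0&\mu-\sigma\end{pmatrix}Z-VZ,\qquad V=\begin{pmatrix}V_1&V_2\\V_2&V_1\end{pmatrix}. \]
For a number $\sigma<0$, Volterra iteration from $+\infty$ gives a solution $Y(\sigma,x)=e^{-\sqrt{\mu-\sigma}x}((0,1)+O(Q^{p-1}))$, which is analytic in $\sigma$.

We claim that $\partial_xY(\sigma,0)\neq0$; this is the argument of \cite{CGP}. The functions $v_\pm=Y_2\pm Y_1$ are positive near $+\infty$ and satisfy $L_\pm v_\pm=\sigma v_\mp$. With $q_-=Q$ and $q_+=-Q'$,
\[ (q_\pm v_\pm'-q_\pm'v_\pm)(x)=\sigma\int_x^{+\infty}q_\pm v_\mp. \]
So both ratios $v_\pm/q_\pm$ decrease on any half line where $v_+,v_->0$. Hence $v_\pm>0$ on $(0,+\infty)$, and $v_-'(0)<0$.

For $x_1$ large, define a function $z(t)$ by $Z_2(x_1)=Y_2(D,x_1)z$, and let $\tilde Z=Z-Y(D,x)z$. We have $\tilde Z_1=O(\jb tQ^{p-1})$. By \eqref{slow}, $\tilde Z_1$ is thus given by the Volterra integral of its source from $+\infty$. The component $\tilde Z_2$ is $O(\jb t)$ and vanishes at $x_1$, so it is given by the integral term in \eqref{dir}. Consequently $\sup_{x\geq x_1}\|\jb t^{-1}\tilde Z\|$ is bounded by $CQ(x_1)^{p-1}$ times itself. Thus $\tilde Z=0$ for $x\geq x_1$, and then for all $x$. Since $Z$ is even, $\partial_xY(D,0)z=0$, and the claim gives $z=0$.

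It follows that the time spectrum of $\eta$ is contained in $\{0\}$, so that $\eta$ is affine in $t$. Finally, $L_+$ has no nonzero even bounded null solution, and those of $L_-$ are multiples of $Q$. Hence $\eta=c(\partial_\mu Q+itQ)+ic'Q$.
\end{proof}

We now define the distance at which the soliton is overtaken, and its size there:
\[ X=\inf\Big\{x\geq0:\ \sup_t\big||U(t,x)|-Q(x)\big|\geq\tfrac12Q(x)\Big\},\qquad m=Q(X). \]
For $|x|\leq X$ we have $|\eta|\lesssim Q$ and $|h|\lesssim Q^{p-1}|\eta|$. By Lemma \ref{size}, $m\lesssim\eps$.

\begin{lem}\label{cross}
We have $X\lesssim\log(1/\eps)$, so that $m\gtrsim\eps^C$ for some $C$. For every fixed $A\geq0$ and all $y\geq0$,
\begin{equation}\label{far}
\|U(X-A+y)\|\lesssim m,\qquad\|P_kf(U)(X-A+y)\|\lesssim m^p\jb{ky}^{-2}.
\end{equation}
There is $c_1>0$ such that, for every base time,
\begin{equation}\label{ratio}
|\eta(t,x)|\lesssim Q(x)e^{-c_1(X-|x|)}\qquad\text{for }|x|\leq X,\ |t|\leq\eps^{-1/2}.
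\end{equation}
\end{lem}

\begin{proof}
Let $\psi\in C_c^\infty((-\infty,0))$ and $1\leq X'\leq X$. On $[X'-1,X']$, the function $\psi(D)\eta$ and its second derivative are $O(Q)$, hence so is its first derivative. We solve \eqref{eta} from $X'$ towards the left and use \eqref{slow}:
\begin{equation}\label{cauchy}
|\psi(D)\eta(t,x)|\lesssim e^{\kappa(X'-x)}Q(X')+\eps\jb tQ(x)^{p-1}\qquad(0\leq x\leq X').
\end{equation}

Suppose that $X/\log(1/\eps)\to\infty$, and take $t_0$ as base time. Lemma \ref{maxp}, with $x_0=-1$, gives $\|P_k\xi\|\lesssim\eps k^{-1/2}$ for $k\geq1$. The equation gives $\|\partial_x^2P_{\leq k}\xi\|\lesssim\eps k^2$. So the functions $\eta/\eps$ are equicontinuous, and converge locally uniformly to a solution $\eta_\infty$ of \eqref{lin}. We have $\eta_\infty(0)\neq0$ and $\int\eta_\infty(0)\varphi=0$. By \eqref{cauchy} with $X'=\min(X,\log^2\eps)$, Lemma \ref{liou} applies to $\eta_\infty$. This contradicts the choice of $\varphi$, and proves the first claim.

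Lemma \ref{maxp}, with $x_0=X$ and $B\lesssim X^{-\gamma}M$, gives $|U|\lesssim m$ for $x\geq X$. Its bound on $\partial_tU$, with $x_0=X-A$, then gives \eqref{far}.

To prove \eqref{ratio}, write $1=\psi_-+\psi_0+\psi_+$, with supports in $\{\sigma\leq-\mu-1\}$, $[-\mu-2,-\sigma_0]$ and $\{\sigma\geq-2\sigma_0\}$ respectively. Here $\sigma_0>0$ is small. Let $t=0$ and $0\leq x\leq X$. The part $\psi_0(D)\eta$ is bounded by \eqref{cauchy}, with $X'=X$. By \eqref{volt}, \eqref{kernel} and \eqref{far},
\[ |\psi_-(D)\eta|\lesssim\eps Q(x)^{p-1}+m^pX^{1/2}. \]
Since $|h|\lesssim\eps\jb tQ^{p-1}+m^p$ everywhere, \eqref{green} gives
\[ |\psi_+(D)\eta|\lesssim\eps e^{-\sqrt{\mu_0-3\sigma_0}\,x}+m^p. \]
As $X\lesssim\log(1/\eps)$, both are $\lesssim\eps^{1/2}Q(x)$ if $\sigma_0$ is small enough, and $\eps^{1/2}\leq e^{-c_1X}$ if $c_1$ is small enough. This proves \eqref{ratio} at $t=0$. The base time is arbitrary, and $|\theta(t)-\mu t|\lesssim\eps|t|$. This gives \eqref{ratio} in general.
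\end{proof}

\subsection{Reduction to a sum of exponentials}

We now fix the base time so that
\begin{equation}\label{base}
\big||U(0,X)|-m\big|\geq m/3.
\end{equation}
Write $h=\mathcal V\eta+R$, and let $[\,\cdot\,]$ be the supremum over $|x|\leq X$ and $|t|\leq c\,\eps^{-1/2}$. Thus $[\eta]\lesssim\eps^{1/2}$.

The kernels that we apply on this region have $L^1$ norm $O(\eps^N)$ outside $|t|\leq\eps^{-1/4}$. They act on functions which are $O(\eps^{-C})$ for all times, while $m\gtrsim\eps^C$. Each of the finitely many convolutions therefore costs only a harmless error and a decrease of $c$. We do not mention this again. Sources located in $|x|>X$ are bounded globally in time by \eqref{far}.

\begin{lem}(Inversion of the linearized operator)\label{inv}
There are a constant $C_1\geq2$ and a symmetric set $\Sigma\subset\R$, of bounded diameter and cardinality and containing $0$ and $\pm\mu$, with the following property. Let $\nu=\eps^{1/(8C_1)}$. Let $\psi$ be a real even cutoff, smooth at scale $\nu$, with $\psi(D)$ bounded on $L^\infty_t$, which vanishes within distance $\nu$ of $\Sigma$. Then
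\[ [\psi(D)\eta]\lesssim\nu^{-C_1}\big([\psi(D)R]+m^p\big). \]
If $\psi$ vanishes on a large enough fixed interval, $\nu^{-C_1}$ can be replaced by $X^{C_1}$.
\end{lem}

\begin{proof}
Let $Z=\psi(D)(\eta,\bar\eta)$ and $\mathbf R=\psi(D)(R,\bar R)$. By \eqref{green},
\begin{equation}\label{LS}
Z=\mathcal G(D)(VZ+\mathbf R).
\end{equation}
Here $\mathcal G(\sigma)$ is diagonal, and its entries are the convolutions in $x$ with $e^{-|x|\omega_\pm}/(2\omega_\pm)$. The functions $\omega_\pm=\sqrt{\mu\pm\sigma}$ are the boundary values of the principal branches from $\Im\sigma<0$. Only frequencies $k\gtrsim\sqrt\nu$ occur, so \eqref{kernel} and \eqref{far} give
\[ |\mathcal G(D)\mathbf R|\lesssim\nu^{-1}X^2\jb x^{1/2}\big([\psi(D)R]+m^p\big). \]
With $w=e^{-\sqrt{\mu_0}|x|}$, it remains to invert $1-\mathcal K(D)$, where $\mathcal K(\sigma)=w\mathcal G(\sigma)Vw^{-1}$ is a compact operator on $C_0(\R)^2$.

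For $|\sigma|\geq\Lambda$, \eqref{kernel} shows that the time kernel of $\mathcal K$, smoothly cut off, has $L^1$ norm $O(\Lambda^{-1/4})$ and finite moments. If $\Lambda$ is a large constant, the Neumann series gives an inverse with bounded norm and moments. No power of $\nu$ is lost in this range, which proves the last statement.

Near any real point, $\mathcal K$ is meromorphic in a local variable $z$. This variable is $\sigma$, except at $\sigma=\mp\mu$, where it is $\omega_\pm$ and there is a simple pole with residue of rank one. Moreover $1-\mathcal K$ is invertible when $\Im\sigma$ is very negative. By the analytic Fredholm theorem, $(1-\mathcal K)^{-1}$ is locally the quotient of a bounded holomorphic family by a scalar holomorphic function. The latter converges, as $\mu\to\mu_0$, to a function which is not identically zero. It therefore has a bounded number of zeros $z_i$, and is $\gtrsim\prod|z-z_i|$.

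Cover $[-2\Lambda,2\Lambda]$ by finitely many such neighborhoods. Let $\Sigma$ consist of $0$, $\pm\mu$, the real parts of the values of $\sigma$ at all the $z_i$, and their opposites. At distance at least $\nu/2$ from $\Sigma$, Cauchy's estimates give $\|\partial_\sigma^j(1-\mathcal K)^{-1}\|\lesssim\nu^{-C-j}$. After a cutoff, the time kernel is thus $O(\nu^{-C}\jb{\nu t}^{-N})$. This bounds $wZ$, and then $Z$ by \eqref{LS}.
\end{proof}

\begin{lem}\label{conc}
One can write $\eta=\eta_*+e$, where $[e]\lesssim\eps^{-1/8}m^p$ and $\|\eta_*(x)\|\lesssim\|\eta(x)\|$. The time spectrum of $\eta_*$ is contained in a bounded number of intervals of length $O(\nu)$, all in a fixed compact set.

Let $\Psi$ be a real even cutoff to $|\sigma|\approx\lambda^2$, with $\lambda$ large, and let $A$ be a large constant. Then, on the time window,
\begin{equation}\label{high}
[\Psi(D)\eta]\lesssim X^{C_1}m^p,\qquad|\Psi(D)R|\lesssim m^p(\lambda^{-N}+\eps^{1/4})\quad\text{for }|x|\leq X-A.
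\end{equation}
\end{lem}

\begin{proof}
Fix $J>p\sqrt{\mu_0}/c_1$. Let $R_J(\eta)$ be the Taylor polynomial of $R$ in $(\eta,\bar\eta)$ of degree less than $J$. Its terms of degree $l\geq2$ have coefficients $O(Q^{p-l})$. By \eqref{ratio},
\[ |R-R_J(\eta)|\lesssim Q^{p-J}|\eta|^J\lesssim m^p. \]

Let $\Sigma_0=\Sigma$, let $\Sigma_{l+1}$ be the set of sums of $J$ elements of $\Sigma_l$, and let $\nu_l=(4J)^l\nu$. Set
\[ \psi_l(\sigma)=\prod_{s\in\Sigma_l}\Big(1-\chi\Big(\frac{\sigma-s}{\nu_l}\Big)\Big),\qquad e_l=\psi_l(D)\eta,\qquad\eta_l=\eta-e_l. \]
The operator $\psi_l(D)$ is bounded on $L^\infty_t$. Hence $\eta_l$ is $O(\eps^{1/2})$ and obeys \eqref{ratio}, and $[R_J(\eta)-R_J(\eta_l)]\lesssim\eps^{1/2}[e_l]$. By construction $\psi_{l+1}(D)R_J(\eta_l)=0$. Lemma \ref{inv} gives
\[ [e_{l+1}]\lesssim\eps^{-1/8}\big(\eps^{1/2}[e_l]+m^p\big). \]
Since $m\gtrsim\eps^C$, a bounded number of steps produces $\eta_*=\eta_l$ and $e=e_l$.

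For $\lambda$ large, $\Psi(D)R_J(\eta_*)=0$, so $[\Psi(D)R]\lesssim m^p$. The first bound in \eqref{high} follows from Lemma \ref{inv}. For $|x|\leq X-A$ with $A$ large, we have $|\eta_*|\leq Q/2$. By Bernstein's inequality, all time derivatives of $\eta_*$ obey \eqref{ratio}. So all time derivatives of $R(\eta_*)-R_J(\eta_*)$ are $O(m^p)$. Since $R(\eta)-R(\eta_*)=O(\eps^{1/2}[e])$, the second bound follows.
\end{proof}

\begin{lem}\label{sum}
For every fixed $A$, there is a free solution
\[ W(t,x)=\sum_{j=1}^{N_0}c_je^{i\tau_jt-\sqrt{\tau_j}\,x}, \]
with $N_0$, $c_j$ and $\tau_j\geq0$ bounded, such that
\[ U(t,X+x)=m\big(W(t,x)+O(\nu^{1/8})\big)\qquad\text{for }|t|\leq\nu^{-1/8},\ -A\leq x\leq\nu^{-1/8}. \]
\end{lem}

\begin{proof}
We work from $x_0=X-A-1$ and use \eqref{far}. Let $k_0\approx\nu^{1/4}$. As in the proof of Lemma \ref{maxp}, the first derivatives of $P_{\leq k_0}U$ are $O(k_0m+m^p/k_0)$. This part of $U$ is therefore constant up to $O(m\nu^{1/8})$.

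For $k>k_0$, the integrals in \eqref{volt} and \eqref{dir} are $O(k^{-2}m^p)$, and their sum is admissible. There remains $\sum_{k>k_0}P_k^+e^{-y\omega}U(x_0)$, with $y\geq1$. This multiplier has norm $O(\log\frac1\nu)$, so we may replace $U(x_0)$ by $e^{i\mu t}(Q+\eta_*)(x_0)$.

Split this last function into a bounded number of pieces of size $O(m)$, with spectra within $O(\nu)$ of points $\tau_j$. On each piece, the multiplier equals its value at $\tau_j$ up to an operator of norm $O(\nu^{1/2}+y\nu^{3/4})$. The piece itself equals $e^{i\tau_jt}$ times its value at $t=0$, up to $O(m\nu|t|)$.
\end{proof}

\subsection{The zeros of $W$}

After extraction, $c_j$ and $\tau_j$ converge. Then $W$ converges, locally uniformly on $\mathbb C^2$, to a sum $W_\infty$ of the same form. It is the limit of $U(t,X+x)/m$, so it does not depend on $A$. By \eqref{ratio}, $W_\infty=e^{i\mu_0t-\sqrt{\mu_0}x}(1+O(e^{c_1x}))$ for $x\leq0$. By \eqref{base}, $|W_\infty(0,0)|\neq1$. Therefore \emph{$W_\infty$ contains at least two frequencies, and the largest is $\mu_0$}.

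We first describe an entire free solution $W$ near a zero, placed at the origin. Let $d$ be the order of vanishing of $W(0,\cdot)$. Then $W=\sum_{i\geq d}w_iH_i$ with $w_d\neq0$, where $H_i=e^{it\partial_x^2}x^i$ is homogeneous of degree $i$ when $t$ is given weight $2$. Since Hermite polynomials have real simple roots,
\[ H_d=x^\iota P,\qquad P(t,x)=\prod_{l=1}^{\lfloor d/2\rfloor}(x^2+i\varpi_lt), \]
where $\iota\in\{0,1\}$ is the parity of $d$ and the $\varpi_l>0$ are distinct. For real $(t,x)$ we have $|P|\approx(|t|+x^2)^{\lfloor d/2\rfloor}$. The winding number of $P$ around the origin is zero, since its factors avoid the negative axis.

If $d$ is odd, $t^{-(d+1)/2}W(t,tv)$ is holomorphic, and at $t=0$ it is affine and nonconstant in $v$. The implicit function theorem gives a holomorphic root $x=s(t)+ib(t)$, where $s$ and $b$ are real for real $t$ and vanish at $0$. If $d$ is even, set $s=0$. In both cases
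\begin{equation}\label{factor}
W=(y-ib(t))^\iota\,W_1(t,y),\qquad y=x-s(t),
\end{equation}
where $W_1$ is holomorphic and equals $w_dP$ plus terms of higher degree. For small real $t\neq0$, the other roots of $W(t,\cdot)$ are $\pm\sqrt{-i\varpi_lt}\,(1+o(1))$. They come in pairs, one on each side of the real axis.

\begin{lem}\label{zero}
$W_\infty$ has a real zero of odd order at which $b$ changes sign.
\end{lem}

\begin{proof}
For $B$ large, one exponential dominates $W_\infty$ on $x\leq-B$, and another one on $x\geq B$. Let
\[ \Delta(t)=\int_{-B}^B\Im\frac{\partial_xW_\infty}{W_\infty}\,dx. \]
A nonzero real combination of $N_0$ real exponentials has fewer than $N_0$ real zeros. Hence $|\Delta|\leq N_0\pi$. On the other hand, $\Delta(t)$ is congruent modulo $\pi$ to the continuous function
\[ \arg W_\infty(t,B)-\arg W_\infty(t,-B)=(\tau_{\min}-\mu_0)t+O(1), \]
which is unbounded. So the two one-sided limits of $\Delta$ must differ at some time. Near a zero, the contribution to $\Delta$ of each pair of roots tends to $0$. That of the root $s+ib$ is $\pi\operatorname{sgn}b(t)+o(1)$. The lemma follows.
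\end{proof}

We fix $A$ large enough for \eqref{high} and with $A>B+3$, and we let $W$ be given by Lemma \ref{sum}.

The zeros of $W$ may degenerate as $n\to\infty$. We therefore choose a scale at which their structure does not change. A \emph{window} is a pair of sequences $K_\pm\to\infty$ with $\log K_+/\log K_-\to\infty$. A sequence bounded by a power of $K_-$ is \emph{tame} if its inverse is also bounded by a power of $K_-$. It is \emph{negligible} if it is $O(K_+^{-c})$ for some $c>0$. Both properties persist in smaller windows.

Given such a sequence $a_n$, compare $\log(1/|a_n|)$ with $\sqrt{\log K_-\log K_+}$. After extraction, $a_n$ is tame or negligible in one of the two halves of the window. By a diagonal argument, we can \emph{sort} countably many sequences in this way. We start from the window $(X,1/\eps)$, and after the last sorting we set $\log K=\sqrt{\log K_-\log K_+}$. Tame sequences and their inverses are then $K^{o(1)}$, and negligible ones are $O(K^{-\infty})$. In particular $X=K^{o(1)}$, while $\eps$ and $\nu$ are $O(K^{-\infty})$.

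\begin{lem}\label{struct}
After a bounded translation in time, one can choose $K$, a tame radius $\rho$, a length $L_1=K^{o(1)}$ and a bounded number of real points $x_c$, at mutual distances larger than $4\rho$, such that the following hold. We write $\mathcal N(x)=\sum_{i<N_0}|\partial_x^iW(0,x)|$, which is bounded for $x\geq-A$.
\begin{enumerate}
\item For each $N$, $W$ is constant up to $O(K^{-\infty})$ on $L_1\leq x\leq K^N$, $|t|\leq K^N$.
\item If $|t|\leq K^{-1/4}$ and $x\geq-A$ is at distance at least $\rho/2$ from all the $x_c$, then $|W|\geq K^{-o(1)}\mathcal N(x)$ and $|\partial_t^jW|\lesssim\mathcal N(x)$.
\item If $|t|\leq K^{-1/4}$ and $|x-x_c|\leq\rho$, then $W/\mathcal N(x_c)$ is given, up to $O(K^{-\infty})$, by \eqref{factor} centered at $x_c$. The functions $s,b,W_1$ are holomorphic and $O(K^{o(1)})$ for $|t|\leq4\rho^2$, $|y|\leq2\rho$. The coefficient $w_d$ is tame, and $|W_1|\approx|w_dP|$ at real points. If $\iota=1$, either $b\equiv0$, or $b=\beta t^j(1+O(K^{o(1)}t))$ with $j\geq1$ and $\beta$ tame.
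\item One of these points, $x_e$, satisfies $|x_e|\leq B+1$, $\mathcal N(x_e)\approx1$, $\iota=1$ and $b\not\equiv0$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: choice of $x_e$.} The zero given by Lemma \ref{zero} is isolated. By \eqref{factor}, $W_\infty$ has winding number $\pm1$ on the boundary of a small box around it, and so does $W$.

In this box, let $\mathcal R(t)$ be the resultant in $x$ of the Weierstrass polynomials of $W(t,x)$ and $\overline{W(\bar t,\bar x)}$. It converges to the corresponding resultant for $W_\infty$. The latter is not identically zero, by the description of the roots given above. Hence $\mathcal R$ has a bounded number of zeros, and $W$ has a bounded number of real zeros in the box. Moreover, for some fixed $N_1$, for real $(t,x)$ in the box, and for small $r$,
\begin{equation}\label{loj}
|W(t,x)|\gtrsim|\mathcal R(t)|,\qquad\max_{|t'-t|\leq r}|\mathcal R(t')|\gtrsim r^{N_1}.
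\end{equation}
The first bound is B\'ezout's identity.

Sort the mutual distances of these real zeros, and the derivatives $\partial_x^iW$ at each of them. At each zero, let $d$ be the first $i$ for which the derivative is tame. It is at most the order of the limiting zero. Group the zeros which are at negligible distance, and surround each group by a parabolic circle of sufficiently small tame radius. If $d$ is even, then $W=w_dH_d(1+o(1))$ on that circle, so the winding number is zero. Therefore one of the zeros has $d$ odd. We translate time so that it is $(0,x_e)$.

\emph{Step 2: the line $t=0$.} Sort the $\tau_j$. Item (1) follows, with $L_1=(\log K)^2$ divided by the smallest tame $\sqrt{\tau_j}$.

The function $W(0,\cdot)$ solves a constant coefficient ODE of order $N_0$ with bounded roots. So the functions $W(t,x+z)/\mathcal N(x)$, for $x\in\R$, lie in a compact family of nonzero entire free solutions. A sum of $N_0$ exponentials with real exponents in $[-\Lambda,0]$ has at most $N_0-1+\Lambda/\pi$ zeros in the strip $|\Im z|\leq1$ \cite[Part III, Problem 206.2]{PS}. Call $z_i$ those of $W(0,\cdot)$. By compactness and Hurwitz's theorem,
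\[ |W(0,z)|\approx\mathcal N(x)\prod_{|z_i-x|<1}|z-z_i|\qquad\text{for }x\in\R,\ |z-x|\leq\tfrac12. \]
Sort $|\Im z_i|$ and $\min(1,|z_i-z_{i'}|)$. Group the $z_i$ with negligible imaginary part and negligible mutual distances. Represent each group by a real point $x_c$, one of which is $x_e$. This gives (2), for any tame $\rho$.

\emph{Step 3: the local form.} If the group at $x_c$ has $d$ elements, the coefficients $w_i$ of $W/\mathcal N(x_c)$ at $(0,x_c)$ are negligible for $i<d$, and $w_d$ is tame. Discard the negligible ones. The construction of \eqref{factor} then applies on a bidisc of tame radius.

Sort the Taylor coefficients of $b$. If one of them is tame, discard those which precede the first tame one. Otherwise $b=O(K^{-\infty})$ for $|t|\leq K^{-1/4}$, and we replace $b$ by $0$. Taking $\rho$ small enough gives (3). Finally, if $b\equiv0$ at $x_e$, then $W=O(K^{-\infty})$ along $y=0$, $|t|\leq1/K$. This contradicts \eqref{loj}, and proves (4).
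\end{proof}

\subsection{The radiation emitted by the zeros}

From now on, packets have frequency comparable to $K$, and their amplitudes $\alpha$ stay in a bounded subset of $C_c^\infty(\R\setminus\{0\})$. By \eqref{F} and Lemma \ref{sum},
\begin{equation}\label{f0}
f(U)(t,X+x)=m^p\big(af_0(W(t,x))+O(K^{-\infty})\big)\qquad\text{for }|t|\leq K^N,\ -A\leq x\leq K^N.
\end{equation}
We show that this source radiates at $t=0$, and at no other nearby time.

\begin{lem}\label{quiet}
Let $\Phi$ focus at $(t',x')$, with $|t'|\leq K^{-2/3}$ and $|x'|\leq2X$, and let $r\approx K^{-3/2}$. Then
\[ \iint_{x>X-A}\big(1-\chi(t/r)\big)f(U)\bar\Phi=O(m^pK^{-\infty}). \]
The same holds for the region $x<-X+A$.
\end{lem}

\begin{proof}
By evenness it suffices to treat the first region. We split it smoothly into three parts.

For $x-X\geq K^N$, the term with $\chi(t/r)$ lies off the rays of $\Phi$. The time spectrum of $\Phi$ lies in $|\tau|\approx K^2$. So \eqref{far} bounds the other term by $m^p\int_{K^N}^\infty y^{-3/2}dy\lesssim m^pK^{-N/2}$.

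For $L_1\leq x-X\leq2K^N$, we may take $f(U)$ constant, by \eqref{f0} and Lemma \ref{struct}(1). The integral in $t$ is then $O(m^pK^{-\infty})$, because $rK^2\approx K^{1/2}$.

For $x-X\leq2L_1$, only the times $|t|\leq K^{-1/2}$ contribute. We use \eqref{f0}, decompose dyadically into regions $|t|\approx r'\gtrsim r$, and expand $\bar\Phi$ in plane waves $e^{i(k^2t-kx)}$ with $|k|\approx K$. We also use a partition of unity in $x$ adapted to items (2) and (3) of Lemma \ref{struct}. In case (2), $|\partial_t^jf_0(W)|\leq K^{o(1)}$.

In case (3), we replace $W$ by \eqref{factor} and use the variables $(t,y)$. Each of the two factors, differentiated $l$ times in $t$, is bounded by $K^{o(1)}(r')^{-l}$ times its own modulus. Hence $|\partial_t^lf_0(W)|\leq K^{o(1)}(r')^{-l}$. The phase has $t$ derivative $k^2-ks'(t)\approx K^2$.

In both cases, each integration by parts in $t$ gains a factor $K^{-1/2+o(1)}$.
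\end{proof}

Fix a nonzero $\alpha\geq0$ supported in $(1,2)$. Let $\Phi_\lambda$ be the packet \eqref{packet} focusing at $(0,X+x_e)$, and set $r_\lambda=K^{1/2}\lambda^{-2}$. The next lemma is the only place where the irrationality of $p$ is used.

\begin{lem}\label{emit}
It is impossible that, for every fixed integer $i\geq0$ and $\lambda=2^iK$,
\[ \iint_{|x-x_e|\leq\rho}\chi(t/r_\lambda)f_0(W(t,x))\bar\Phi_\lambda(t,X+x)\,dx\,dt=O(K^{-\infty}). \]
\end{lem}

\begin{proof}
\emph{Step 1: a one dimensional expansion.} Let $\Theta$ be smooth and supported in $[-2R_*,2R_*]$, with $R_*\geq1$. For $N>p$ and real $|b|\leq1$, we claim that
\begin{multline}\label{exp}
\int f_0(Y-ib)\Theta(Y)\,dY=\sum_{l<N}a_lb^l\int f_0(Y)\Theta^{(l)}(Y)\,dY\\+\sum_{l<N}a_l^\pm|b|^{p+1+l}\Theta^{(l)}(0)+O\big(R_*^{p+1}|b|^N\|\Theta\|_{C^N}\big),
\end{multline}
where $\pm$ is the sign of $b$.

If $\Theta$ vanishes to order $N$ at $0$, the left side is $C^N$ in $b$, because $|\partial_b^Nf_0(Y-ib)|\lesssim|Y|^{p-N}$. If $\Theta=Y^l\chi(Y)$, scale out $b$ on $|Y|\leq2|b|$, and expand in powers of $b/Y$ elsewhere. As $p\notin\mathbb Z$, the result is a smooth function of $b$ plus a multiple of $|b|^{p+1+l}$. These two cases give the form of the expansion. By scaling, the coefficient of $b^l$ is a homogeneous distribution of degree $p-l\notin\mathbb Z$. It is thus determined by its values for $Y\neq0$, and is a multiple of $\partial_Y^lf_0$. This proves \eqref{exp}. The first singular coefficient is the finite part
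\[ a_0^\pm=\mp i\ \mathrm{f.p.}\!\int(1+v^2)^{\frac{p-1}2}dv=\mp i\sqrt\pi\,\frac{\Gamma(-p/2)}{\Gamma((1-p)/2)}\neq0. \]

\emph{Step 2: expansion in $\hbar=1/\lambda$.} Suppose that the estimate in the lemma holds. Use Lemma \ref{struct}(3)--(4), and set $t=\hbar^2T$, $y=\hbar Y$ and $R_*=K^{2/3}$. Let $\Phi^0$ be the packet of frequency $1$ and amplitude $\alpha$ focusing at the origin. Since $|T|\leq2K^{1/2}$, the region $|Y|\geq R_*$ lies off its rays. We obtain
\[ \mathcal A(\hbar):=\iint f_0(Y-ib_\hbar(T))\,\Theta_\hbar(T,Y)\,dY\,dT=O(K^{-\infty}), \]
where
\begin{align*}
b_\hbar(T)&=\hbar^{-1}b(\hbar^2T)=\beta\hbar^{2j-1}T^j\big(1+O(K^{o(1)}\hbar^2T)\big),\\
\Theta_\hbar&=\chi\Big(\frac T{K^{1/2}}\Big)\chi\Big(\frac Y{R_*}\Big)f_0\big(\hbar^{1-d}W_1(\hbar^2T,\hbar Y)\big)\,\bar\Phi^0\big(T,Y+\hbar^{-1}s(\hbar^2T)\big).
\end{align*}
We regard these as functions of $\hbar\in[0,1/K]$, with $K$ fixed. By Lemma \ref{struct}(3), they are smooth in $\hbar$ for $T\neq0$, and
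\[ |\partial_\hbar^i\partial_Y^l\Theta_\hbar|\lesssim K^{o(1)}R_*^{(d-1)p+i}(1+|T|^{-l/2}),\qquad|\partial_\hbar^i(b_\hbar/\hbar)|\lesssim K^{o(1)}|T|R_*^i. \]

We apply \eqref{exp} for each $T$. The singularity $|T|^{-l/2}$ is always multiplied by at least $l$ factors of $b_\hbar$, so every term is integrable in $T$. In the terms of index $l$, we factor out $\hbar^l$ or $\hbar^{\varrho+l}$, where $\varrho=(2j-1)(p+1)$. We expand the remaining factor in $\hbar$ to order $N-l$. As $\hbar R_*\leq K^{-1/3}$, this gives
\[ \mathcal A(\hbar)=\sum_{l<N}A_l\hbar^l+\sum_{l<N}B_l\hbar^{\varrho+l}+O(K^{C-N/3}). \]
The coefficients do not depend on $\hbar$, and $C$ does not depend on $N$.

\emph{Step 3: the coefficient $B_0$.} We have
\[ B_0=a_0^+|\beta|^p\beta\int\chi\Big(\frac T{K^{1/2}}\Big)T^j|T|^{jp}f_0\big(w_dP(T,0)\big)\bar\Phi^0(T,0)\,dT. \]
The cutoff can be removed up to $O(K^{-\infty})$, because $\Phi^0(\cdot,0)$ is a Schwartz function. Since $P(T,0)$ is a nonzero multiple of $T^{(d-1)/2}$, the factor in front of $\bar\Phi^0$ is a tame multiple of $|T|^q$ or of $|T|^q\operatorname{sgn}T$. Here $q=j(p+1)+\frac{d-1}2p$ is irrational. The Fourier transform of such a function, evaluated at $\kappa^2$, is a nonzero multiple of $\kappa^{-2q-2}$. Since $\alpha\geq0$, we conclude that $|B_0|\geq K^{-o(1)}$.

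The $2N$ exponents $l$ and $\varrho+l$ are distinct, because $\varrho$ is irrational. Evaluate the expansion at $\hbar=2^{-i}/K$ for $0\leq i<2N$, and invert the resulting Vandermonde system. This gives $|B_0|K^{-\varrho}\lesssim K^{C-N/3}$, which is false for $N$ large.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

We first show that no wave of frequency $K$ is present near the soliton just before $t=0$. Let $\Psi_0,\Psi_1,\dots$ be real even cutoffs to $|\sigma|\approx K^2$, each equal to $1$ on the support of the previous one. Set
\[ I_i=\Big[-(i+1)K^{-3/4},\ -\frac{K^{-5/4}}{i+1}\Big],\qquad M_i=\sup_{t\in I_i,\ |x|\leq X-A}|\Psi_i(D)\eta|. \]
We evaluate $\Psi_i(D)\eta$ at a point $(t',x')$ of this set by \eqref{green}, and distinguish the sources according to their position $x$.

For $|x|>X-A$, the source is $e^{-i\mu t}f(U)$, since $\Psi_i(D)f(Q)=0$. The part of the kernel with $\tau<0$ is a power of $K$ times the conjugate of a packet focusing at $(t',x')$. In this region it is concentrated at times $t\leq t'$. We may therefore insert the factor $1-\chi(K^{3/2}t)$, and Lemma \ref{quiet} bounds the result by $O(m^pK^{-\infty})$. The part with $\tau>0$ decays like $e^{-cK|x-x'|}$, so only $|x|\leq X-A+1$ matters. There $W$ is bounded away from zero, so $f_0(W)$ is smooth. By \eqref{f0}, this part is also $O(m^pK^{-\infty})$.

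For $|x|\leq X-A$, \eqref{high} shows that the source is $\mathcal V\Psi_{i+1}(D)\eta+O(m^pK^{-\infty})$. The kernel has $L^1_t$ norm $O(K^{-1/2}X^{1/2})$. Up to rapidly decaying tails, it is supported at lags between $-K^{-3/2}$ and $K^{-3/4}$, so that it only sees times in $I_{i+1}$. Altogether,
\[ M_i\lesssim K^{-1/2+o(1)}M_{i+1}+O(m^pK^{-\infty}). \]
Since $M_i\lesssim X^{C_1}m^p$ by \eqref{high}, iteration gives $M_0=O(m^pK^{-\infty})$. Using \eqref{high} again,
\begin{equation}\label{core}
\Psi_0(D)h=O(m^pK^{-\infty})\qquad\text{for }t\in I_0,\ |x|\leq X-A.
\end{equation}

Now let $\lambda=2^iK$, with $i$ fixed, and choose $\Psi_0$ equal to $1$ on the time spectrum of $e^{-i\mu t}\Phi_\lambda$. By Lemma \ref{rep},
\[ \iint_{\R^2}f(U)\bar\Phi_\lambda=0. \]
In the region $|x|\leq X-A$, we may replace $f(U)$ by $e^{i\mu t}\Psi_0(D)h$. The packet moves to the right, and focuses at time $0$ at distance at least $1$ to the right of this region. So it crosses the region at times $-CX/K\leq t\leq-c/K$, which belong to $I_0$. By \eqref{core}, this region contributes $O(m^pK^{-\infty})$.

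In the region $|x|>X-A$, Lemma \ref{quiet} allows us to insert the factor $\chi(t/r_\lambda)$. On its support, the packet is concentrated in $|x-X-x_e|\leq K^{-1/3}$. By \eqref{f0}, and since $a\neq0$, we arrive at
\[ \iint_{|x-x_e|\leq\rho}\chi(t/r_\lambda)f_0(W(t,x))\bar\Phi_\lambda(t,X+x)\,dx\,dt=O(K^{-\infty}) \]
for every fixed $i$. This contradicts Lemma \ref{emit}, and proves Proposition \ref{rigid}.

Finally, let $u$ be as in Theorem \ref{main}, and define $\theta(t)$ and $\mu(t)$ by \eqref{mod} with $u$ in place of $U$. By Lemma \ref{limit} and Proposition \ref{rigid}, every sequence $t_n\to+\infty$ has a subsequence along which $u(t_n)$ converges locally uniformly to some $e^{i\theta}Q_\mu$. By \eqref{mod}, $e^{i\theta(t_n)}\to e^{i\theta}$ and $\mu(t_n)\to\mu$ along it. Hence $u(t)-e^{i\theta(t)}Q_{\mu(t)}\to0$ locally uniformly. The estimate \eqref{mod2}, which holds for $u$ as well, gives $\theta'-\mu\to0$ and $\mu'\to0$. \qed

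\end{document}
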